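# Symplectic circle actions with two fixed points, and a Delzant construction for non-Hamiltonian actions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a symplectic circle action with exactly two fixed points on a closed symplectic six-manifold, answering a question of Jang and Tolman. Every set of weights allowed by topology occurs, and there is an example with $c_1=0$ and $\pi_1=\mathbb Z$. The examples come from a general construction that turns a periodic Delzant polyhedron into a closed symplectic manifold with a non-Hamiltonian torus action. We use it to determine, for every torus and in every dimension, which isotropy representations at a fixed point force a symplectic action to be Hamiltonian.

## 1. Introduction

### Previous results

Frankel [Fr] proved that a Kähler circle action with a fixed point on a closed connected Kähler manifold is Hamiltonian. McDuff [Mc] proved the symplectic analogue in dimension four, and gave a six-dimensional counterexample with fixed tori. Tolman [T] found the first counterexample with isolated fixed points; it has 32. Jang and Tolman [JT] obtained $2k$ fixed points for every $k\ge5$. Both constructions use K3 surfaces, and ten fixed points is the smallest number I know of in the literature.

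A Hamiltonian circle action on a closed $2n$-manifold has at least $n+1$ fixed points. For an action that only preserves an almost complex structure, one fixed point is impossible and three occur only when $n=2$. Two occur only when $n=1$, or when $n=3$ and the weights are
$$\{a,b,-a-b\}\quad\text{and}\quad\{-a,-b,a+b\}$$
for positive integers $a,b$ [Ko, PT, J1]. These weights occur on $S^6$. Whether they can occur on a symplectic manifold was left open in [PT] and [T, §1], and is posed as a problem in [JT, §1] and [J2, §2].

### New results

**Theorem A.** *Let $(a_1,b_1),\dots,(a_k,b_k)$, $k\geq1$, be pairs of coprime positive integers, and let $\Gamma$ be a finitely presented group. There is a closed connected symplectic six-manifold $M$ with $\pi_1(M)\cong\mathbb Z\times\Gamma$ and an effective non-Hamiltonian symplectic circle action with exactly $2k$ fixed points, whose weights are*
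$$\pm\{a_i,\;b_i,\;-a_i-b_i\},\qquad i=1,\dots,k.$$
*There is also an example with exactly two fixed points, $\pi_1(M)\cong\mathbb Z$, and $c_1(M)=0$ in $H^2(M;\mathbb Z)$.*

Combined with known obstructions, this settles several realization problems.

**Corollary B.** *Consider effective circle actions with finite nonempty fixed set on closed connected manifolds.*

1. *In dimension six, the possible numbers of fixed points of non-Hamiltonian symplectic actions are exactly the positive even integers.*
2. *The least number of fixed points of a symplectic action in dimensions $6,8,10,12$ is $2,4,6,4$, respectively. Each is attained by a non-Hamiltonian action.*
3. *The weights of a six-dimensional almost complex action with at most four fixed points are those of a non-Hamiltonian symplectic action if and only if both signs occur at every fixed point.*
4. *A nonempty list of triples, each with sum zero, is the list of weights of a six-dimensional symplectic action if and only if it has the form in Theorem A.*

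In particular, the bound $n+1$ fails for symplectic actions.

Kim [Ki] proved that an effective symplectic $T^{n-1}$-action with a fixed point on a closed connected $2n$-manifold is Hamiltonian; see also [HK]. Products of the known examples with spheres give non-Hamiltonian $T^{n-2}$-actions with fixed points, but a subtorus of codimension one is then Hamiltonian. We show that Frankel's theorem can fail in all directions at once, up to the rank Kim's theorem permits.

**Theorem C.** *For every $n\ge3$ there is an effective symplectic $T^{n-2}$-action on a closed connected symplectic $2n$-manifold, with exactly $(n-1)!$ fixed points, such that no nontrivial one-parameter subgroup is Hamiltonian.*

Finally, we answer the local form of the question "what forces a symplectic action to be Hamiltonian?" Let $w_1,\dots,w_n$ be weights of a torus $T$, with zeros and repetitions allowed. Let $I$ be the set of indices that occur with positive coefficient in some relation $\sum d_iw_i=0$ with all $d_i\ge0$. Let $r$ be the rank of $\{w_i:i\in I\}$.

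**Theorem D.** *The weights $w_1,\dots,w_n$ occur at a fixed point of a non-Hamiltonian symplectic $T$-action on some closed connected symplectic $2n$-manifold if and only if $1\le r\le |I|-2$.*

For a circle, the condition is that $n\ge3$ and both signs occur. In Theorem D other fixed components may have positive dimension. Necessity follows quickly from the theorems of McDuff and Kim; the new part is existence.

### Method

The toric manifold of a periodic Delzant polyhedron has a quotient whose end is a flat symplectic torus bundle. This is a symplectic version of Mumford's degeneration of abelian varieties [Mu], which we build with Lerman's cuts [Le]. We show that its monodromy can be cancelled by commutators and by rank-one degenerations on which a given proper subtorus acts locally freely. The pieces then glue exactly. The cancellation uses the relation among the cusps of a modular curve, familiar from elliptic modular surfaces [Sh].

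The degeneration that gives two fixed points is the classical hexagonal one. It also appears in the recent constructions of complex structures on $S^6$ [AC, Vi]. No result of those papers is used here.

The existence of actions with two fixed points is proved by the end of Section 4.

**Conventions.** We take $S^1=\mathbb R/\mathbb Z$ and $\iota_{X_f}\omega=-df$. The symplectic orthogonal of a subspace $K$ of $(V,\sigma)$ is $K^\sigma$.

## 2. Building blocks

### 2.1 Periodic polyhedra

Let $K$ be a Euclidean space of dimension $g$. Let $N\subset K$ be a lattice on which the inner product is rational, and let $\Pi\subset N$ have finite index. A *$\Pi$-periodic polyhedron* is a set
$$\Delta=\{(x,h)\in K\times\mathbb R:\ h\ge\psi(x)\},$$
where $\psi$ is convex, is locally the maximum of finitely many affine functions with gradients in $N\otimes\mathbb Q$, and $\psi(x)-\frac12|x|^2$ is $\Pi$-periodic. Periodicity says that $\Delta$ is preserved by the maps
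$$A_q(x,h)=\big(x+q,\ h+\langle x,q\rangle+\tfrac12|q|^2\big),\qquad q\in\Pi .$$

Since $\psi$ grows quadratically, the facets are compact. There are finitely many modulo $\Pi$. Each has a defining inequality
$$\ell(x,h)=d\,h-\langle\nu,x\rangle+c\ge0,$$
with $d>0$ and primitive *normal* $(-\nu,d)\in N\oplus\mathbb Z$. Because $\Pi\subset N$, the maps $A_q$ permute these functions $\ell$. We call $\Delta$ *Delzant* if the normals at every vertex form a basis of $N\oplus\mathbb Z$.

**Example 2.1 (Voronoi polyhedra).** Let $N=\mathbb Z^g$, and let $R$ be the set of linear forms $x_i+\dots+x_j$ with $1\le i\le j\le g$. Choose positive rationals $l_\rho$ for $\rho\in R$, and put
$$|x|^2=\sum_{\rho\in R}l_\rho\,\rho(x)^2,\qquad \psi(x)=\max_{\nu\in N}\big(\langle\nu,x\rangle-\tfrac12|\nu|^2\big)=\tfrac12|x|^2-\tfrac12\operatorname{dist}(x,N)^2 .$$
This defines an $N$-periodic polyhedron. Its facets lie over the Voronoi cells and have normals $(-\nu,1)$, $\nu\in N$. Its vertices correspond to the top-dimensional Delaunay cells, which we now identify.

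The hyperplanes $\rho\in\mathbb Z$ cut $K$ into unimodular simplices, $g!$ of them modulo $N$. Indeed, in the coordinates $y_j=x_1+\dots+y_j-y_{j-1}$, that is, the partial sums of the $x_i$, they are the lattice translates of the simplices $0\le y_{\pi(1)}\le\dots\le y_{\pi(g)}\le1$, with $\pi$ a permutation.

For such a simplex $\{k_\rho\le\rho\le k_\rho+1\}$, the function
$$\sum_\rho l_\rho(\rho-k_\rho)(\rho-k_\rho-1)$$
has the form $|x-x_0|^2-\text{const}$. It is nonnegative on $N$ and vanishes there exactly at the vertices of the simplex. So these simplices are the Delaunay cells. At the vertex of $\Delta$ corresponding to the simplex with vertices $\nu_0,\dots,\nu_g$, the normals are $(-\nu_i,1)$, and these form a basis. Thus $\Delta$ is Delzant.

### 2.2 The block of a polyhedron

Let $(V,\sigma)$ be a symplectic vector space with a lattice $\Lambda$ on which $\sigma$ is rational, and put $F=V/\Lambda$. For a rational isotropic subspace $K$ and $S=\sum c_i\delta_i^2\in\operatorname{Sym}^2K$, define
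$$\mu_S(z)=z+\sum c_i\,\sigma(z,\delta_i)\,\delta_i .$$
Then $\mu_S\in Sp(V)$. We have $\mu_S\mu_{S'}=\mu_{S+S'}$ for $S,S'\in\operatorname{Sym}^2K$, and $\gamma\mu_S\gamma^{-1}=\mu_{\gamma S}$ for $\gamma\in Sp(V)$. Call $S$ *integral* if $\mu_S$ preserves $\Lambda$.

Suppose $S$ is integral and positive definite, and write $\mu=\mu_S$. Give $K$ the inner product for which $S$ is the sum of the squares of an orthonormal basis. Put
$$x(z)=\mu z-z\in K,\qquad N=K\cap\Lambda,\qquad \Pi=x(\Lambda)\subset N .$$
Then $\langle x(z),k\rangle=\sigma(z,k)$ for $k\in K$. Consider the symplectic manifold
$$Z_\mu=(F\times\mathbb R^2)\big/\big((z,s,\phi)\sim(\mu z,s,\phi+1)\big),\qquad \omega=\sigma+ds\wedge d\phi .$$
Define $\widetilde Z$ in the same way, with $V/N$ in place of $F$. It covers $Z_\mu$ with deck group $\Lambda/N$.

On $\widetilde Z$, the function $\langle x,k\rangle$ generates translation by $k\in K$. The function
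$$h=s+\tfrac12|x|^2$$
has flow $(z+t\,x(z),\,s,\,\phi+t)$, which has period one. Hence
$$\Phi=(x,h):\widetilde Z\to K\times\mathbb R$$
is the moment map of a free action of $(K/N)\times S^1$. A deck transformation $\lambda$ satisfies $\Phi\circ\lambda=A_{x(\lambda)}\circ\Phi$.

Given a $\Pi$-periodic Delzant polyhedron $\Delta$, let $\widetilde Y$ be the symplectic cut of $\widetilde Z$ along $\Delta$. As a space, it is $\Phi^{-1}(\Delta)$ with the orbits of the subtorus spanned by the normals collapsed over each face. Near the face $\ell_1=\dots=\ell_j=0$, it is the reduction of $\widetilde Z\times\mathbb C^j$ at
$$\ell_i\circ\Phi-\pi|\zeta_i|^2=0,\qquad i=1,\dots,j.$$
This reduction is smooth by the Delzant condition.

The deck transformations are symplectomorphisms permuting the functions $\ell\circ\Phi$, so they act symplectically on $\widetilde Y$. The map $\widetilde Y\to V/K$ induced by $z$ is equivariant, and $\Lambda/N$ is a lattice in $V/K$. The action is therefore free and proper. We call the symplectic manifold
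$$Y=\widetilde Y/(\Lambda/N)$$
a *block with monodromy $\mu$*. Its *divisor* is the part coming from $\partial\Delta$.

**Lemma 2.2.**

1. *The function $s$ is proper and bounded below on $Y$. For large $s_0$, the region $\{s\ge s_0\}$ of $Y$ is the region $\{s\geq s_0\}$ of $Z_\mu$.*
2. *For a rational subspace $\mathfrak h\subset K^\sigma$, the torus $H=\mathfrak h/(\mathfrak h\cap\Lambda)$ acts symplectically on $Y$ by translating $z$.*
3. *If also $\mathfrak h\cap K=0$, this action is locally free.*

*Proof.* The space $Y$ is obtained from the closed subset $\{s\ge\psi(x)-\frac12|x|^2\}$ of $Z_\mu$ by identifications along its boundary. The function $\psi-\frac12|x|^2$ is bounded, which gives (1).

Translations by $K^\sigma$ commute with $\mu$ and preserve $\Phi$. Those in $\Lambda$ are deck transformations. This gives (2).

For (3), the map $Y\to V/(K+\Lambda)$ is equivariant, and $H$ acts locally freely on the target. ∎

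Every periodic Delzant polyhedron has a *toric block* $Y_\Delta$. Given $(K,N,\Pi,\Delta)$, take
$$V=K\oplus K,\qquad\Lambda=\Pi\oplus N,\qquad\sigma\big((x,y),(x',y')\big)=\langle x,y'\rangle-\langle x',y\rangle. \tag{1}$$
Identify $K$ with the Lagrangian subspace $0\oplus K$, and let $S$ be dual to the inner product. Then $\mu(x,y)=(x,y+x)$. The fibres of $\Phi$ are single orbits, so $\widetilde Y$ is the toric manifold of $\Delta$.

The torus $K/N$ acts on $Y_\Delta$, freely away from the divisor. A vertex with normals $n_0,\dots,n_g$ gives a fixed point. Its weights $w_i$ are determined by
$$(\xi,0)=\sum_i w_i(\xi)\,n_i,\qquad\xi\in K. \tag{2}$$

**Lemma 2.3.** *Let $H\subset K/N$ be a subtorus on which no weight at any vertex vanishes. Then the fixed points of $H$ in $Y_\Delta$ correspond bijectively to the vertices of $\Delta$ modulo $\Pi$.*

*Proof.* A point over the relative interior of a face is fixed exactly when $\mathfrak h\oplus0$ lies in the span of the normals of that face. Every face contains a vertex. If the face has positive dimension, the inclusion forces one of the weights (2) at that vertex to vanish on $\mathfrak h$. ∎

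### 2.3 Gluing

Fix a nonzero rational isotropic subspace $\mathfrak h\subset V$, with torus $H$, and put
$$G=\{\gamma\in Sp(V):\ \gamma\Lambda=\Lambda,\ \gamma|_{\mathfrak h}=\mathrm{id}\}.$$
The monodromy of a block lies in $G$ exactly when $\mathfrak h\subset K^\sigma$.

**Lemma 2.4.** *Let $Y_0,\dots,Y_m$ be blocks with monodromies $\mu_i\in G$. Suppose $\mu_0\cdots\mu_m$ is a product of $p$ commutators in $G$. For large $s_i$, the compact pieces $\{s\le s_i\}\subset Y_i$ can be glued to a flat $F$-bundle $P$ over a surface of genus $p$ to form a closed connected symplectic manifold $M$. The torus $H$ acts symplectically on $M$ and freely on $P$. No nonzero element of $\mathfrak h$ is Hamiltonian.*

*Proof.* Let $\Sigma$ be a compact connected orientable surface of genus $p$ with $m+1$ boundary circles. Its fundamental group has the standard presentation with the single relation
$$c_0\cdots c_m=\prod_{j=1}^p[a_j,b_j],$$
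where the $c_i$ are coherently oriented boundary loops. By hypothesis there is a homomorphism $\pi_1\Sigma\to G$ with $c_i\mapsto\mu_i$. Put $P=(F\times\widetilde\Sigma)/\pi_1\Sigma$.

Choose collars $[s_i,s_i+\varepsilon)\times\mathbb R/\mathbb Z$ with coordinates $(s,\phi)$, so that $c_i$ corresponds to $\phi\mapsto\phi+1$. The forms $ds\wedge d\phi$ all induce the same orientation of $\Sigma$. After shrinking the collars, they extend to an area form. Its sum with $\sigma$ descends to a symplectic form on $P$.

Since $G$ fixes $\mathfrak h$ pointwise, $H$ acts freely and symplectically on $P$ by translations. Over the $i$-th collar, $P$ is equivariantly symplectomorphic to the region $s_i\le s<s_i+\varepsilon$ of $Z_{\mu_i}$. Lemma 2.2 therefore allows us to glue.

For $0\ne\xi\in\mathfrak h$, the form $\iota_\xi\omega$ restricts on a fibre $F$ to the nonzero constant form $\sigma(\xi,\cdot)$. So it is not exact. ∎

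## 3. The closing theorem

**Theorem 3.1.** *Let $\Delta\subset K\times\mathbb R$ be a periodic Delzant polyhedron with $\dim K=g$, and let $H\subset K/N$ be a subtorus with $0<\dim H<g$. There is a closed connected symplectic $(2g+2)$-manifold $M$ with an effective symplectic $H$-action such that:*

1. *a neighbourhood of the divisor of $Y_\Delta$ embeds in $M$ symplectically and equivariantly;*
2. *$H$ acts locally freely outside this divisor;*
3. *no nonzero element of $\mathfrak h$ is Hamiltonian.*

We work with the data (1), so that $\mathfrak h\subsetneq K\subset V$. An *admissible twist* is a map $\mu_{c\delta^2}$, where $c>0$, the vector $\delta\in\mathfrak h^\sigma\setminus\mathfrak h$ is rational, and $c\delta^2$ is integral. Admissible twists lie in $G$, and conjugation by $G$ permutes them.

By Example 2.1 in rank one and Lemma 2.2(3), every admissible twist is the monodromy of a block on which $H$ acts locally freely. We always use these Voronoi blocks for admissible twists.

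The construction of the block requires $c>0$. The next lemma shows that, modulo commutators, this sign restriction does not matter.

**Lemma 3.2.** *In $G/[G,G]$, the inverse of an admissible twist is a product of admissible twists.*

*Proof.* Let $\tau=\mu_{c\delta^2}$ be admissible. The radical of $\sigma$ on $\mathfrak h^\sigma$ is $\mathfrak h$, so there is a rational $\epsilon\in\mathfrak h^\sigma$ with $c\,\sigma(\epsilon,\delta)=1$.

Let $SL_2(\mathbb Z)$ act on the symplectic plane with basis $(\delta,\epsilon)$, and trivially on its symplectic orthogonal, which contains $\mathfrak h$. Then $\tau=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. This splitting of $V$ is rational. Hence, for sufficiently divisible $m\ge3$, the principal congruence subgroup $C_m$ of level $m$ preserves $\Lambda$, and so $C_m\subset G$.

The group $C_m$ acts freely on the upper half-plane, and the quotient is a closed surface with finitely many punctures. Coherently oriented loops around the punctures represent $\tau^m$ and conjugates $\gamma_j\tau^m\gamma_j^{-1}$ with $\gamma_j\in SL_2(\mathbb Z)$. The sum of these loops is null-homologous, so
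$$\tau^m\prod_j\gamma_j\tau^m\gamma_j^{-1}\in[C_m,C_m]\subset[G,G].$$
Each $\gamma_j\tau^m\gamma_j^{-1}=\mu_{mc(\gamma_j\delta)^2}$ lies in $C_m$ and is an admissible twist. Thus $\tau^{-1}\equiv\tau^{m-1}\prod_j\gamma_j\tau^m\gamma_j^{-1}$ has the required form. ∎

**Lemma 3.3.** *For every integral $S\in\operatorname{Sym}^2K$, the map $\mu_S$ lies in the group generated by admissible twists.*

*Proof.* The functionals $\sigma(\lambda,\cdot)|_K$, for $\lambda\in\Lambda$, form a lattice commensurable with $N^*$. By the elementary divisor theorem, $N$ has a basis $e_i$ such that this lattice has basis $d_ie_i^*$, with $d_i\in\mathbb Q_{>0}$ and $d_j/d_i\in\mathbb Z$ for $i<j$.

A symmetric tensor $\sum S_{ij}\,e_i\otimes e_j$ is integral exactly when $d_iS_{ij}\in\mathbb Z$ for all $i\le j$. So the group of integral tensors is generated by the integral tensors
$$e_i^2/d_i\qquad\text{and}\qquad(e_i+e_j)^2/d_i\quad(i<j).$$

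Let $c\delta^2$ be one of these generators. If $\delta\notin\mathfrak h$, it defines an admissible twist. If $\delta\in\mathfrak h$, choose $u\in N\setminus\mathfrak h$, which is possible because $\mathfrak h\ne K$. Then
$$c\delta^2=3c(\delta+u)^2-3c(\delta+2u)^2+c(\delta+3u)^2 .$$
After replacing $u$ by a sufficiently divisible multiple, each $c(\delta+ju)^2$ is integral. For $j=1,2,3$ it defines an admissible twist. ∎

*Proof of Theorem 3.1.* Let $\mu$ be the monodromy of $Y_\Delta$. Lemmas 3.2 and 3.3 give admissible twists $\tau_1,\dots,\tau_m$ with
$$\mu\,\tau_1\cdots\tau_m\in[G,G]. \tag{3}$$
Apply Lemma 2.4 to $Y_\Delta$ and the blocks of the $\tau_i$. ∎

## 4. Two fixed points, and Theorem C

Let $a,b$ be coprime positive integers. Take Example 2.1 with $g=2$ and $\Pi=N=\mathbb Z^2$, and let $H$ be the circle generated by $\xi=(a,b)$.

Modulo $N$ there are two Delaunay triangles, with vertex sets $\{0,e_1,e_2\}$ and $\{0,-e_1,-e_2\}$. Formula (2) reads
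$$\xi=-\sum w_i\nu_i,\qquad\sum w_i=0.$$
It gives the weights $\{a+b,-a,-b\}$ and $\{-a-b,a,b\}$. Lemma 2.3 and Theorem 3.1 now yield the following.

**Proposition 4.1.** *There is an effective non-Hamiltonian symplectic circle action on a closed connected symplectic six-manifold with exactly two fixed points, whose weights are $\pm\{a,b,-a-b\}$.* ∎

*Proof of Theorem C.* Take Example 2.1 with $g=n-1$ and $\Pi=N$. By (2), the weights at a vertex are, up to sign, the linear parts of the barycentric coordinates of a simplex. They therefore form a finite set of nonzero linear forms on $K$. Choose a rational hyperplane $\mathfrak h\subset K$ on which none of them vanishes identically, and apply Theorem 3.1 and Lemma 2.3. ∎

## 5. Proof of Theorem A

### 5.1 A split fibre and a base of genus zero

In Proposition 4.1, choose the inner product
$$|x|^2=bx_1^2+ax_2^2+(x_1+x_2)^2,$$
and put $Q=ab+a+b$. Then
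$$\langle(a,b),y\rangle=Q(y_1+y_2),\qquad\langle(1,-1),y\rangle=by_1-ay_2 .$$
Choose $y\in\mathbb Z^2$ with $by_1-ay_2=1$. In $\Lambda=\mathbb Z^2\oplus\mathbb Z^2$, put
$$\xi=(0,(a,b)),\qquad u=(0,y),\qquad v=((1,-1),0).$$
Then $\sigma(v,u)=1$, $\ \sigma(u,\xi)=\sigma(v,\xi)=0$, and $\sigma(\Lambda,\xi)=Q\mathbb Z$.

Since $\sigma$ is integral on $\Lambda$, the unimodular sublattice $\Lambda_2=\mathbb Zu+\mathbb Zv$ splits off orthogonally:
$$\Lambda=\Lambda_1\oplus\Lambda_2,\qquad\Lambda_1=\mathbb Z\xi+\mathbb Z\eta,\qquad\sigma(\xi,\eta)=Q .$$
Thus $F$ is a product of two symplectic 2-tori, of areas $Q$ and $1$, and the circle acts on the first.

The admissible twists $\alpha=\mu_{u^2}$ and $\beta=\mu_{v^2}$ generate $SL(\Lambda_2)\subset G$. Their product acts by
$$\alpha\beta:\quad v\mapsto v+u\mapsto u\mapsto-v, \tag{4}$$
so $(\alpha\beta)^6=1$.

**Lemma 5.1.** *Every element of $[G,G]$ is a product of admissible twists.*

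*Proof.* Let $G_1$ be the normal closure of $SL(\Lambda_2)$ in $G$. Since $(\alpha\beta)^6=1$, every element of $G_1$ is a product of conjugates of $\alpha$ and $\beta$, without inverses. It therefore suffices to show that $G/G_1$ is abelian.

Let $U$ be the kernel of the action of $G$ on $(\xi^\sigma\cap\Lambda)/\mathbb Z\xi\cong\Lambda_2$. Then $G=SL(\Lambda_2)\,U$. For $\rho\in U$, let $\theta(\rho)\in\Lambda_2$ be the class of $\rho\eta-\eta$. The map $\theta$ is a homomorphism, and $\theta(\gamma\rho\gamma^{-1})=\gamma\,\theta(\rho)$ for $\gamma\in SL(\Lambda_2)$.

An element of $\ker\theta$ preserves $\Lambda_1$, hence also $\Lambda_2$, on which it acts trivially. It has the form $\mu_{c\xi^2}$ and so is central in $G$.

For $\gamma=\alpha\beta$, formula (4) gives $\gamma+\gamma^{-1}=1$ on $\Lambda_2$. Hence $\rho$ and $(\gamma\rho\gamma^{-1})(\gamma^{-1}\rho\gamma)$ have the same image under $\theta$, and they differ by a central element. In $G/G_1$ the second element equals $\rho^2$. So every $\rho\in U$ is central in $G/G_1$. As $U$ maps onto $G/G_1$, this group is abelian. ∎

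By Lemma 5.1, we can extend (3) to a relation
$$\mu\,\tau_1\cdots\tau_m=1 \tag{5}$$
with all $\tau_i$ admissible. Appending $(\alpha\beta)^6$, we may assume that $\beta$ is one of the $\tau_i$. Let $M(a,b)$ be the manifold given by Lemma 2.4 with $p=0$.

**Lemma 5.2.** *For any such relation (5), both $M(a,b)$ and the complement $M'$ of a fibre of $P$ have infinite cyclic fundamental group, generated by $\eta$. The loops $\xi,u,v$ and the meridian of the fibre are trivial in $\pi_1(M')$.*

*Proof.* In a compact piece $\{s\le s_i\}$, the divisor has codimension two, and its complement deformation retracts onto the boundary. So the fundamental group of the boundary surjects onto that of the piece.

In the cover $\widetilde Y$, the circle generated by a normal $(-\nu,1)$ has fixed points, so its orbits are null-homotopic. These normals generate $N\oplus\mathbb Z$. Hence the piece kills its lattice $N$. It also kills the boundary circle $\{z=0\}$, which is an orbit of the flow of $h$.

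Remove a fibre from $P$. The zero section identifies the fundamental group of the result with $\Lambda\rtimes\pi_1(\Sigma\setminus\mathrm{pt})$. Since $\Sigma$ has genus zero, the loops $c_0,\dots,c_m$ generate $\pi_1(\Sigma\setminus\mathrm{pt})$. By van Kampen's theorem, this whole subgroup dies in $\pi_1(M')$, including the meridian, and $\Lambda\to\pi_1(M')$ is onto.

The toric block kills $\xi$ and $u$, and the block of $\beta$ kills $v$. Thus $\eta$ generates. It has infinite order even in $M(a,b)$, because $\int_\eta\iota_\xi\omega=Q\ne0$. ∎

### 5.2 Arbitrary lists and fundamental groups

Put $M_i=M(a_i,b_i)$, and divide its symplectic form by the corresponding integer $Q_i$. A fibre of $M_i$ then has an invariant neighbourhood $E\times E_i\times D$ with the product form. Here $E$ is the standard torus of area one, on which the circle translates, $E_i$ is a torus of area $1/Q_i$, and $D$ is a small disc.

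By Gompf [Go, Theorem 4.1 and its proof], there is a closed connected symplectic four-manifold $X$ with $\pi_1X\cong\Gamma$ that contains a symplectic torus $T_0$ of square zero with $\pi_1T_0\to\pi_1X$ trivial. Scale the form so that $T_0$ has area $1/\prod_jQ_j$.

In a product neighbourhood of $T_0\cong\mathbb R^2/\mathbb Z^2$, consider
$$T_i=\big\{(m_it_1,\ t_2,\ \varepsilon_ie^{2\pi\sqrt{-1}\,t_1}):\ t_1,t_2\in\mathbb R/\mathbb Z\big\},\qquad m_i=\prod_{j\ne i}Q_j,$$
with distinct small $\varepsilon_i>0$. These are disjoint embedded symplectic tori of square zero and area $1/Q_i$. By the symplectic neighbourhood theorem, $E\times T_i\subset E\times X$ also has an invariant neighbourhood $E\times E_i\times D$, after shrinking $D$.

Form the symplectic sum [Go] of $E\times X$ with all the $M_i$. The gluing maps are the identity on $E\times E_i$ times an area-preserving map that turns the punctured disc inside out. They are therefore equivariant. The resulting action has exactly the required fixed points. It is effective and non-Hamiltonian, as one sees on a copy of $E$.

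By Lemma 5.2 and van Kampen's theorem, the fundamental group is the quotient of $\pi_1E\times\pi_1(X\setminus\bigcup T_i)$ that kills $\xi$, the meridians, and the push-offs of the groups $\pi_1T_i$. This quotient is $\mathbb Z\times\Gamma$, which proves the first assertion of Theorem A.

### 5.3 An explicit example with $c_1=0$

Take $a=b=1$ and $y=(0,-1)$, so that $Q=3$. The Gram matrix of $(u,\xi)$ is $\left(\begin{smallmatrix}2&-3\\-3&6\end{smallmatrix}\right)$. Inverting it shows that $\mu=\mu_S$ with
$$S=2u^2+2u\xi+\tfrac23\xi^2 .$$
We have the identity
$$S+\tfrac13(3u+\xi)^2+(2u+\xi)^2+(u-3\xi)^2+(u-\xi)^2+u^2=6(u+\xi)^2+6(u-\xi)^2, \tag{6}$$
since both sides equal $12u^2+12\xi^2$. The five terms added to $S$ define admissible twists $\tau_1,\dots,\tau_5$. The first is integral because $\sigma(\Lambda,3u+\xi)\subset3\mathbb Z$.

Put $\alpha_\pm=\mu_{(u\pm\xi)^2}$ and
$$B_\pm=(\alpha_\pm^{-5}\beta\alpha_\pm^{5})(\alpha_\pm^{-4}\beta\alpha_\pm^{4})\cdots(\alpha_\pm^{-1}\beta\alpha_\pm)\,\beta .$$
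Since $\sigma(v,u\pm\xi)=1$, the computation (4) gives $\alpha_\pm^6B_\pm=(\alpha_\pm\beta)^6=1$. Thus (6) yields
$$\mu\,\tau_1\cdots\tau_5\,B_-B_+=1 . \tag{7}$$
This is a relation (5) with seventeen admissible twists, including $\beta$. The resulting manifold $M$ has two fixed points, and $\pi_1M\cong\mathbb Z$ by Lemma 5.2. We show that the line bundle $\mathcal D=\det_{\mathbb C}TM$ has vanishing first Chern class.

*On a block.* Let $K_i$ be the isotropic subspace of the $i$-th block. Then $L_i=K_i+\mathbb R\xi$ is Lagrangian in $V$ and is fixed pointwise by the monodromy. Off the divisor, $L_i\oplus\mathbb R\partial_\phi$ is an orientable Lagrangian distribution, so it determines a nowhere zero section of $\mathcal D$. Multiply this section by $e^{-2\pi\sqrt{-1}\phi}$ and call the result $\kappa_i$.

Near the facet $\ell=0$ with normal $(-\nu,1)$, use the coordinates $\ell$, $\phi$ and
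$$z'=z-\phi\,(x(z)-\nu)\in V/N .$$
In these coordinates $\omega=\sigma+d\ell\wedge d\phi$. The cut replaces $(\ell,\phi)$ by $\zeta=\sqrt{\ell/\pi}\,e^{2\pi\sqrt{-1}\phi}$, and the distribution becomes $L_i\oplus\mathbb R\sqrt{-1}\,\zeta$. Its determinant winds once around $\zeta=0$. Hence $\kappa_i$ has winding number zero on every meridian of the divisor.

*On the flat bundle.* Let $\mathcal W\to\Sigma$ be the flat oriented plane bundle with fibre $W=\xi^\sigma/\mathbb R\xi$. The invariant vector $\xi$ splits off a trivial complex line from the vertical tangent bundle. So $\mathcal D|_P$ is the pullback of $T\Sigma\otimes_{\mathbb C}\mathcal W$.

On the $i$-th boundary component, $\kappa_i$ is homotopic to the tensor product of $e^{-2\pi\sqrt{-1}\phi}\partial_\phi$ with a generator of $L_i/\mathbb R\xi$. The first framing extends over a disc capping that boundary circle. Hence $T\Sigma$ has relative Euler number $\chi(S^2)=2$.

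For $\mathcal W$, lift each monodromy $\mu_{S_i}$ to the universal cover of $SL(W)$ along the path $\mu_{tS_i}$, $0\le t\le1$. This path fixes the chosen boundary vector. If the product of the lifts is $j$ full positive turns, the relative Euler number is $-j$. This is the usual formula for flat bundles [Mi]; the sign arises because $\phi$ runs against the boundary orientation of $\Sigma$.

Identity (6) holds for the lifts too, because $S\mapsto\mu_S$ is a homomorphism from a vector group. Also, $\alpha_\pm$ both act on $W$ as $\alpha$. So the product of the lifts in (7) is $(\tilde\alpha\tilde\beta)^{12}$. Each of $\tilde\alpha,\tilde\beta$ moves rays forward by an angle in $[0,\pi)$, and (4) then shows that $(\tilde\alpha\tilde\beta)^3$ is a positive half turn. Thus $j=2$.

The total relative Euler number is $2-2=0$, so the sections $\kappa_i$ extend over $P$ without zeros. The class $c_1(\mathcal D)$ is therefore Poincaré dual to the sum of the components of the divisors, weighted by the meridional winding numbers. These all vanish, so $c_1(M)=0$. This completes the proof of Theorem A. ∎

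## 6. Proof of Theorem D

**Lemma 6.1.** *Let $n_i=(-\nu_i,d_i)$, $i=0,\dots,g$, be a basis of $N\oplus\mathbb Z$ with all $d_i>0$. Some periodic Delzant polyhedron has a vertex with these normals.*

*Proof.* Choose a rational inner product and put $p_i=\nu_i/d_i$. Choose $\Pi$ so that its nonzero elements are longer than $2\max|p_i|$, and set
$$\psi(x)=\tfrac12|x|^2+\tfrac12\max_{i,\ q\in\Pi}\big(|p_i|^2-|x-p_i-q|^2\big).$$
This is a locally finite maximum of affine functions with gradients $p_i+q$, and it defines a $\Pi$-periodic polyhedron. Near $0$ it equals $\max_i\langle p_i,x\rangle$. So the origin is a vertex with the required normals.

We now carry out the standard toric resolution periodically. Shrink $\Pi$, keeping the polyhedron, so that no facet meets a nontrivial translate of itself. The facets through any point then lie in distinct orbits. A small generic vertical displacement of each orbit of facets makes the polyhedron simple and keeps the normals at our vertex.

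The *index* of a vertex is the index in $N\oplus\mathbb Z$ of the lattice spanned by its normals. Take a vertex of maximal index, with normals $n_i'$ and facet functions $\ell_i$. If its index exceeds one, there is a primitive lattice vector $\sum t_in'_i$ with $0\le t_i<1$. Impose the inequality $\sum t_i\ell_i\ge\varepsilon$ and all its translates.

For small $\varepsilon>0$, this truncates a compact face and its pairwise disjoint translates. The polyhedron stays simple and periodic, and still no facet meets its translates. A vertex of index $m$ on the truncated face is replaced by vertices of indices $t_im<m$, for those $i$ with $t_i>0$. In particular, no vertex of index one lies on that face, so our vertex is untouched.

Each step lowers either the maximal index or the number of vertex orbits attaining it. The process ends with a Delzant polyhedron. ∎

**Sufficiency.** Suppose $1\le r\le|I|-2$. Adding nonnegative relations, and using rationality, we find positive integers $d_i$, $i\in I$, with greatest common divisor one and $\sum_{i\in I}d_iw_i=0$.

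Let $N$ be the kernel of the map $\mathbb Z^I\to\mathbb Z$ sending the $i$-th basis vector to $d_i$. Split $\mathbb Z^I=N\oplus\mathbb Z$ so that this map is the second projection. Apply Lemma 6.1 to the standard basis of $\mathbb Z^I$, with $g=|I|-1$.

The weights $(w_i)_{i\in I}$ map $T$ onto a subtorus $H\subset K/N$ of dimension $r$, and $0<r<g$. Theorem 3.1 gives a non-Hamiltonian symplectic $T$-action on a closed connected $2|I|$-manifold. By (2), it has a fixed point with weights $(w_i)_{i\in I}$. Take the product with one copy of $\mathbb{CP}^1$, rotated with weight $w_j$, for each $j\notin I$.

**Necessity.** We use McDuff's lemma [Mc]: a symplectic circle action on a closed connected manifold is Hamiltonian if some fixed point has no negative weights.

Suppose the weights occur at a point of $M$, and that $1\le r\le|I|-2$ fails. If $I$ is nonempty then $r\le|I|-1$. So either $r=0$ or $r=|I|-1$.

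If $I=\{1,\dots,n\}$, put $Z=M$. Otherwise, the $w_j$ with $j\notin I$ satisfy no nontrivial nonnegative relation modulo the span of $\{w_i:i\in I\}$. Indeed, adding a large multiple of a positive relation on $I$ would contradict the definition of $I$. By separation, there is an integral $\xi\in\mathfrak t$ with $w_i(\xi)=0$ for $i\in I$ and $w_j(\xi)>0$ for $j\notin I$.

By McDuff's lemma, $\xi$ is Hamiltonian. Its moment map is a Morse–Bott function with even indices. It therefore has a unique component $Z$ of local minima, which contains our point, and $M$ is built from $Z$, up to homotopy, by attaching cells of dimension at least two.

In both cases, $Z$ is a connected $T$-invariant symplectic submanifold of dimension $2|I|$, and $H^1(M;\mathbb R)\to H^1(Z;\mathbb R)$ is injective. The quotient of $T$ that acts effectively on $Z$ has dimension $r$ and has a fixed point. Its action is Hamiltonian, trivially if $r=0$ and by Kim's theorem if $r=|I|-1$. By injectivity, the action on $M$ is Hamiltonian. ∎

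## 7. Proof of Corollary B

**(1)** The number of fixed points in dimension six is even [PT]. Theorem A realizes every positive even number.

**(2)** Let $M$ have two fixed points. Diagonal actions on $M$, $M\times\mathbb{CP}^1$, $M\times\mathbb{CP}^2$ and $M\times M$ give $2,4,6,4$ fixed points. The results on one, two and three fixed points quoted in the introduction give the lower bounds in dimensions $6$, $8$ and $12$. Jang [J3] proved that an almost complex circle action on a closed ten-manifold with a fixed point has at least six.

**(3)** Necessity is McDuff's lemma. The case of two fixed points is Proposition 4.1.

For four fixed points with both signs at each, Jang [J2, Theorem 1.2] proved that, up to reversing the action, the weights are one of the following. The parameters are positive integers, and each pair $(a,b)$, $(c,d)$ is coprime by effectiveness.

- $\pm\{a,b,-a-b\}$ and $\pm\{c,d,-c-d\}$.
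- $\{a,b,-3a-b\}$, $\{3a+b,3a+2b,-2a-b\}$, $\{a+b,-b,-3a-2b\}$ and $\{2a+b,-a,-a-b\}$.
- $\pm\{a,b,-2a-b\}$ and $\pm\{b,2a+b,-a-b\}$.

Theorem A realizes the first list. As Jang observed, the other two follow by equivariant symplectic blow-up once examples with two fixed points exist. For the second, blow up $M(a,a+b)$ at the point with weights $\{a,a+b,-2a-b\}$. For the third, blow up $M(a,b)$ along the invariant symplectic sphere with tangent weights $\pm b$ that lies over an edge of $\Delta$. This sphere is embedded because the endpoints of the edge lie in different $\Pi$-orbits.

**(4)** Sufficiency is Theorem A. Conversely, effectiveness and the sum-zero condition make the weights at each fixed point pairwise coprime. For $m\ge2$, a fixed point with weight $m$ thus lies on a sphere fixed by $\mathbb Z/m$. The other pole of this sphere has weight $-m$ and the same weights modulo $m$.

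So the list has the following property: for each $m\ge2$, the triples containing $m$ can be matched bijectively with those containing $-m$, preserving residues modulo $m$. These residues have the form $\{0,t,-t\}$, so the property survives deleting a triple together with its negative.

Now let $m$ be the largest absolute value in the list. A triple containing $m$ is $\{m,-t,t-m\}$ with $0<t<m$, and its partner must be its negative. Delete this pair and use induction. ∎
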